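# Optimal quantitative propagation of chaos for hard spheres and other collision processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sharpen the abstract mean field theorem of Mischler, Mouhot and Wennberg. Its dominant, dimension-dependent error term is replaced by a term of order $1/N$, and unbounded rates and infinite times are allowed. We apply this to Kac's process for hard spheres and cut-off hard potentials, with any initial law $f_{\rm in}$ of finite energy. Uniformly in time, the $\ell$-particle marginal lies within $C\ell^2\varepsilon_N$ of the tensorized Boltzmann solution in total variation, where $\varepsilon_N=\int\min(\langle v\rangle^4/N,\langle v\rangle^2)\,df_{\rm in}$. Neither $\varepsilon_N$ nor $\ell^2$ can be improved. In particular, the rate is $1/N$ exactly when the fourth moment is finite. For Maxwell molecules with cut-off, and for inelastic collisions with a thermal bath, we prove the optimal bound $C_T\ell/N$ for product test functions.

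## 1. Introduction

Boltzmann's equation rests on the assumption that two particles about to collide are independent. In a finite system this is false, and one would like to know how large the defect is and whether it accumulates with time. Kac [Ka] made the question precise by replacing the deterministic dynamics with a Markov process on $N$ velocities. Start the particles independently with law $f_{\rm in}$. Let $f_t^{N,\ell}$ be the law of $\ell$ of them at time $t$, and let $f_t$ solve the limit equation. *Propagation of chaos* is the convergence $f^{N,\ell}_t\to f_t^{\otimes\ell}$ as $N\to\infty$.

Building on an idea of Grünbaum [Gr], Mischler, Mouhot and Wennberg [MMW, Theorem 2.1] proved an abstract quantitative form of this convergence. For $T<\infty$, $N\ge2\ell$ and normalized test functions $\varphi=\varphi_1\otimes\dots\otimes\varphi_\ell$, it reads
$$\sup_{t<T}|\langle f_t^{N,\ell}-f_t^{\otimes\ell},\varphi\rangle|\le C\frac{\ell^2}N+C_T\,\ell^2\varepsilon(N)+\tilde C_T\,\ell\,\Omega_N .\tag{1.1}$$
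Here $\varepsilon(N)$ measures the mismatch between the generators, and $\Omega_N$ is the mean distance from $f_{\rm in}$ to the empirical measure of $N$ samples. The last term dominates. In the three applications of [MMW] one has $\varepsilon(N)=O(1/N)$, yet the final rate is $N^{-1/(d+4)}$ and requires $d+5$ moments.

Our first result, Theorem 2.1, is abstract. It improves (1.1) in three ways:

- the term containing $\Omega_N$ becomes $O(\ell^2/N)$;
- test functions need not be products, so that total variation is covered;
- the assumptions are weighted and localized, which admits unbounded rates and $T=\infty$.

Our main results are the sharp estimates that we then prove for concrete models.

**(a) Hard spheres and cut-off hard potentials.** For every $f_{\rm in}$ with zero mean and unit energy,
$$\sup_{t\ge0}\|f_t^{N,\ell}-f_t^{\otimes\ell}\|_{TV}\le C\ell^2\int\min\Big(\frac{\langle v\rangle^4}N,\langle v\rangle^2\Big)f_{\rm in}(dv).\tag{1.2}$$
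The dependence on $N$, on $\ell$ and on the tail of $f_{\rm in}$ is optimal (Theorems 4.1 and 4.2).

For hard spheres, Sznitman [Sz] proved chaos without a rate. Mischler and Mouhot [MM] obtained a rate $(\log N)^{-r}$, uniformly in time. Heydecker [H] improved it to $N^{\epsilon-1/d}$ given many moments, and to a small power of $N$ given more than two; see also [No, LXZ]. These results are in Wasserstein distances. The bound $C_T\ell^2/N$ in total variation was known for *bounded* rates on *bounded* time intervals [GM, PPS], and [PPS] points out that its method does not reach hard spheres.

**(b) Maxwell molecules with cut-off, and inelastic collisions with a thermal bath.** For these two models of [MMW], we replace the whole right side of (1.1) by $C_T\ell/N$. This needs no moments and no smoothness, and it is optimal (Theorem 5.1). The earlier bound $C_T\ell^2/N$ gives information only for $\ell\ll\sqrt N$, while ours does so for $\ell\ll N$.

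**(c) The McKean–Vlasov equation.** Corollary 2.2 gives the rate $1/N$ for fixed $\ell$. We claim no novelty for this rate. Weak errors of order $1/N$ were obtained by Kolokoltsov [Ko] on bounded time intervals, also for some unbounded jump rates, and for diffusions in [CST] and, uniformly in time, in [DT].

We borrow several ideas. The three-term splitting of the error comes from [Gr, MMW]. Differentiating the hard sphere flow in weighted total variation comes from [MM]. Adding the initial particles one at a time is a Lindeberg-type argument, used for functionals of empirical measures in [CST, JT]. The main new ingredient for (1.2) is Proposition 4.7, a second order stability estimate that is uniform in time, loses no Hölder exponent, and is *linear* in the fourth moment.

Some questions remain open. We do not treat kernels without cut-off, and (b) is limited to finite times. Our example for the optimality of $\ell^2$ is atomic. We do not know whether a fixed smooth, rapidly decaying datum satisfies (1.2) with $\ell$ in place of $\ell^2$, as happens for diffusions [La].

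Section 2 states the abstract theorem, and Section 3 contains its assumptions and proof. Section 4 treats hard spheres, and Section 5 treats bounded collision rates.

## 2. Propagation of chaos for abstract $N$-particle systems

### 2.1. The particle system and the limiting dynamics

Let $E$ be a Polish space and $(\mathcal Z_t)$ a Markov process in $E^N$. We write $\mathbb E_Z$ for the expectation when $\mathcal Z_0=Z$, and $\mu_Z^N=N^{-1}\sum_i\delta_{z_i}$. The measure $f_t^{N,\ell}$ is the law of the first $\ell$ coordinates of $\mathcal Z_t$ when $\mathcal Z_0$ has law $f_{\rm in}^{\otimes N}$.

Let $\mathcal P_0$ be the set of finitely supported probability measures. The limiting dynamics is a semigroup $S_t$ on a set of probability measures $\mathcal P\supset\mathcal P_0\cup\{f_{\rm in}\}$, and $f_t=S_tf_{\rm in}$.

Fix a normed space $\mathcal G\supset\mathcal P-\mathcal P$. A Borel function $\varphi:E^\ell\to[-1,1]$ is *admissible* if it has the following property. When all but one (respectively two) of its variables are integrated against elements of $\mathcal P$, it defines a linear (respectively bilinear) form of norm at most $1$ on $\mathcal G$.

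For the total variation norm, every Borel $\varphi$ with $|\varphi|\le1$ is admissible. In general, a product of functions bounded by $1$, each of norm at most $1$ in the dual of $\mathcal G$, is admissible. We put
$$\Phi_t(\mu)=\langle(S_t\mu)^{\otimes\ell},\varphi\rangle,$$
and assume that $Z\mapsto\Phi_t(\mu^n_Z)$ is Borel on $E^n$ for every $n$.

Finally, fix Borel functions $m:E\to[1,\infty)$ and $\chi:E\to\mathbb R^p$ with $|\chi|^2\le m$ and $\langle f_{\rm in},m\rangle<\infty$. Consistency and stability will be required only on
$$\mathcal K=\{\mu\in\mathcal P_0:\ |\langle\mu-f_{\rm in},\chi\rangle|\le1\}.$$

### 2.2. The abstract theorem

The assumptions are stated in Section 3. They are symmetry (H1), consistency with a constant $\eta$ (H2), stability with a constant $\Lambda$ (H3), and a continuity property with no rate (H4).

**Theorem 2.1.** *Let $T\in(0,\infty]$, let $1\le\ell\le N$, and let $\varphi$ be admissible. Under* (H1)–(H4),
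$$\sup_{t<T}|\langle f_t^{N,\ell}-f_t^{\otimes\ell},\varphi\rangle|\le\Big(\eta+(11+3\Lambda)\frac{\ell^2}N\Big)\langle f_{\rm in},m\rangle .$$

**Corollary 2.2.** *Assume* (A1)–(A5) *of* [MMW], *with the norm in* (A4) *bounded on $[0,T]$, and assume that $\Omega_n\to0$ as $n\to\infty$. Then the last term of* (1.1) *can be replaced by $C_T\ell^2/N$.*

This form of (A4) is the one established in all three applications of [MMW]. In those applications $\Omega_n\to0$ as soon as $f_{\rm in}$ has two moments.

### 2.3. Main steps of the proof

With $\mathcal Z_0$ of law $f_{\rm in}^{\otimes N}$, the error is at most $\mathcal T_1+\mathcal T_2+\mathcal T_3$, where
$$\begin{aligned}
\mathcal T_1&=|\langle f_t^{N,\ell},\varphi\rangle-\mathbb E\Phi_0(\mu^N_{\mathcal Z_t})|,\\
\mathcal T_2&=|\mathbb E\Phi_0(\mu^N_{\mathcal Z_t})-\mathbb E\Phi_t(\mu^N_{\mathcal Z_0})|,\\
\mathcal T_3&=|\mathbb E\Phi_t(\mu^N_{\mathcal Z_0})-\Phi_t(f_{\rm in})|.
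\end{aligned}$$
The first term is combinatorial and the second compares the two dynamics. In the third, we never estimate the distance from $\mu^N_{\mathcal Z_0}$ to $f_{\rm in}$. Instead we join them by a martingale, along which the first order terms have mean zero. Theorem 2.1 is the sum of Lemmas 3.1, 3.2 and 3.3.

## 3. Assumptions and technical lemmas

### 3.1. Estimate of $\mathcal T_1$

> **(H1) Symmetry.** The transition semigroup of $\mathcal Z_t$ commutes with permutations of the particles.

**Lemma 3.1.** *If $Z\in E^N$ is exchangeable and $|\varphi|\le1$, then $|\mathbb E\varphi(Z_1,\dots,Z_\ell)-\mathbb E\langle(\mu^N_Z)^{\otimes\ell},\varphi\rangle|\le\ell^2/N$. In particular $\mathcal T_1\le\ell^2/N$.*

*Proof.* The second expectation corresponds to drawing $\ell$ indices independently and uniformly. They are distinct except with probability at most $\ell(\ell-1)/(2N)$. Given that they are distinct, we recover the first expectation. ∎

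### 3.2. Estimate of $\mathcal T_2$

> **(H2) Consistency.** Whenever $t<T$ and $\mu_Z^N\in\mathcal K$,
> $$|\mathbb E_Z\Phi_0(\mu^N_{\mathcal Z_t})-\Phi_t(\mu^N_Z)|\le\eta\,\langle\mu_Z^N,m\rangle.$$

In practice this is obtained by comparing generators in Duhamel's formula.

**Lemma 3.2.** *Under* (H2), $\mathcal T_2\le(\eta+2/N)\langle f_{\rm in},m\rangle$.

*Proof.* By Chebyshev's inequality, $\mu^N_{\mathcal Z_0}\notin\mathcal K$ with probability at most $\langle f_{\rm in},m\rangle/N$. Use $|\Phi_t|\le1$ on this event and (H2) on its complement. ∎

### 3.3. Estimate of $\mathcal T_3$

> **(H3) Stability.** For $t<T$ and $\mu\in\mathcal K$ there is a linear map $L_t^\mu$, from finitely supported measures of zero mass into $\mathcal G$, with the following property. Let $g\in\mathcal P_0$ and $z\in E$ be such that $\tilde\mu=\mu+(\delta_z-g)/N\in\mathcal P_0$. Then
> $$\mathsf d_t=S_t\tilde\mu-S_t\mu,\qquad r_t=\mathsf d_t-L_t^\mu(\tilde\mu-\mu)\tag{3.1}$$
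> satisfy $\|\mathsf d_t\|_{\mathcal G}^2+\|r_t\|_{\mathcal G}\le\Lambda N^{-2}\langle\mu+g+\delta_z,m\rangle$.

> **(H4) Continuity.** If $Y_1,Y_2,\dots$ are independent with law $f_{\rm in}$, then $\Phi_t(\mu_Y^n)\to\Phi_t(f_{\rm in})$ in probability for every $t<T$.

Define
$$D\Phi_t(\mu)h=\sum_{j=1}^\ell\big\langle(S_t\mu)^{\otimes(j-1)}\otimes L_t^\mu h\otimes(S_t\mu)^{\otimes(\ell-j)},\varphi\big\rangle .$$
Telescoping the tensor products twice, and using admissibility, gives
$$|\Phi_t(\tilde\mu)-\Phi_t(\mu)-D\Phi_t(\mu)(\tilde\mu-\mu)|\le\ell^2\big(\|\mathsf d_t\|_{\mathcal G}^2+\|r_t\|_{\mathcal G}\big).\tag{3.2}$$

**Lemma 3.3.** *Under* (H3) *and* (H4), $\mathcal T_3\le(3\Lambda\ell^2+8)\langle f_{\rm in},m\rangle/N$.

*Proof.* Write $a(g)=\int\Phi_t(\mu_Z^N)\,g^{\otimes N}(dZ)$.

*Step 1.* Let $g\in\mathcal P_0$ satisfy $|\langle g-f_{\rm in},\chi\rangle|\le1/2$, and let $Z_1,\dots,Z_N$ be independent with law $g$. The probability measures
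$$\mu_k=\frac1N\sum_{i\le k}\delta_{Z_i}+\frac{N-k}Ng,\qquad 0\le k\le N,$$
form a martingale from $g$ to $\mu^N_Z$. Let $\tau$ be the first $k$ with $\mu_k\notin\mathcal K$. Doob's inequality gives $\mathbb P(\tau\le N)\le4\langle g,m\rangle/N$.

The event $\{\tau\ge k\}$ depends only on $Z_1,\dots,Z_{k-1}$. On this event, $D\Phi_t(\mu_{k-1})(\mu_k-\mu_{k-1})$ has conditional mean zero, because $\sum_zg(\{z\})(\delta_z-g)=0$. By (3.2) and (H3),
$$|\mathbb E\Phi_t(\mu_{\tau\wedge N})-\Phi_t(g)|\le\frac{\Lambda\ell^2}{N^2}\sum_{k=1}^N\mathbb E\langle\mu_{k-1}+g+\delta_{Z_k},m\rangle=\frac{3\Lambda\ell^2}N\langle g,m\rangle.$$
Hence $|a(g)-\Phi_t(g)|\le(3\Lambda\ell^2+8)\langle g,m\rangle/N$.

*Step 2.* Take $g=\mu^n_Y$ as in (H4). The condition of Step 1 holds with probability tending to $1$, and $\mathbb E\langle g,m\rangle=\langle f_{\rm in},m\rangle$. Lemma 3.1 gives $|\mathbb Ea(g)-a(f_{\rm in})|\le N^2/n$, and (H4) gives $\mathbb E\Phi_t(g)\to\Phi_t(f_{\rm in})$. Let $n\to\infty$. ∎

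### 3.4. Proof of Corollary 2.2

We keep the estimates of $\mathcal T_1$ and $\mathcal T_2$ from [MMW]. In their notation, we apply Lemma 3.3 with $\mathcal G=\mathcal G_2$, $m=1$ and $\chi=0$.

By (A2), the space $\mathcal P_{\mathcal G_1}$ has finite diameter, so the measures in (H3) satisfy $\|\tilde\mu-\mu\|_{\mathcal G_1}\le C/N$. By (A4), $S_t$ is bounded in $C^{1,1}$ or in $C^{2,1}$ from $\mathcal P_{\mathcal G_1}$ to $\mathcal P_{\mathcal G_2}$. On a set of finite diameter, either bound gives (H3) with $L_t^\mu=DS_t(\mu)$. Finally, (A5) gives $\mathbb E|\Phi_t(\mu_Y^n)-\Phi_t(f_{\rm in})|\le\tilde C_T\ell\,\Omega_n$, which implies (H4). ∎

## 4. Hard spheres and hard potentials with cut-off

### 4.1. The model

Let $E=\mathbb R^d$ with $d\ge3$. The collision kernel is
$$B=|v-v_*|^\gamma\,b\Big(\sigma\cdot\frac{v-v_*}{|v-v_*|}\Big),\qquad 0<\gamma\le1,\quad 0<\inf b\le\sup b<\infty,\quad\int_{\mathbb S^{d-1}}b\,d\sigma=1 .$$
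Hard spheres correspond to $\gamma=1$ and constant $b$. The outgoing velocities are
$$v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma.$$
Kac's process $\mathcal V_t$ has generator
$$G^N\phi(V)=\frac1N\sum_{i<j}\int B\,[\phi(V^{ij})-\phi(V)]\,d\sigma,$$
where $V^{ij}$ is the configuration after $v_i$ and $v_j$ collide. The limit equation is $\partial_tf=Q(f,f)$, with the symmetric bilinear operator
$$\langle Q(f,g),\psi\rangle=\frac12\iiint B\,(\psi'+\psi_*'-\psi-\psi_*)\,f(dv)\,g(dv_*)\,d\sigma .$$
Here $\psi'=\psi(v')$, $\psi_*=\psi(v_*)$, and so on. Observe that
$$\frac1N\sum_{i<j}\int B\,(\mu^N_{V^{ij}}-\mu^N_V)\,d\sigma=Q(\mu_V^N,\mu_V^N).\tag{4.1}$$

We write $w_k=\langle v\rangle^k=(1+|v|^2)^{k/2}$ and $\|h\|_k=\int w_k\,d|h|$, so that $\|\cdot\|_0$ is the total variation norm. The Maxwellian with the same mass, momentum and energy as $f$ is denoted by $\mathcal M_f$. In this section, positive constants depend only on $d,\gamma,b$ and the order of the weight. The rate $\lambda>0$ may be decreased from line to line.

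We use the following results. The first three are due to Lu and Mouhot [LM, §§1.3 and 1.6]. The fourth is classical; see [LM, §1.5].

- **(F1)** For each probability measure $f$ with $\|f\|_2<\infty$ there is a unique solution $S_tf$ that conserves momentum and energy, is continuous for $\|\cdot\|_2$, and is $C^1$ for $\|\cdot\|_0$.
- **(F2)** For $k\ge2$, $\|S_tf\|_k\le C(1+1/t)^{(k-2)/\gamma}$, uniformly for bounded $\|f\|_2$.
- **(F3)** $\|S_tf-\mathcal M_f\|_2\le Ce^{-\lambda t}$, uniformly when the mean and temperature of $f$ stay in a compact subset of $\mathbb R^d\times(0,\infty)$.
- **(F4)** With the same uniformity, the operator $\psi\mapsto\iint B(\psi'+\psi'_*-\psi-\psi_*)\mathcal M_f(dv_*)d\sigma$ is symmetric in $L^2(\mathcal M_f)$. It vanishes on $\operatorname{span}(1,v,|v|^2)$ and is at most $-\lambda$ on the orthogonal complement.

### 4.2. Statement of the results

Any law of finite energy, other than a Dirac mass, can be normalized by translating and dilating velocities and rescaling time. We therefore assume $\langle f_{\rm in},v\rangle=0$ and $\langle f_{\rm in},|v|^2\rangle=1$, and set
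$$\varepsilon_N=\int\min\Big(\frac{\langle v\rangle^4}N,\langle v\rangle^2\Big)f_{\rm in}(dv).$$
This always tends to $0$. For $2\le q\le4$ it is at most $\|f_{\rm in}\|_q\,N^{-(q-2)/2}$.

**Theorem 4.1.** *There is $C=C(d,\gamma,b)$ such that, for all such $f_{\rm in}$ and all $1\le\ell\le N$,*
$$\sup_{t\ge0}\|f_t^{N,\ell}-f_t^{\otimes\ell}\|_0\le C\ell^2\varepsilon_N .$$

**Theorem 4.2 (Optimality).**

(i) *For all such $f_{\rm in}$ and all $N$,*
$$\liminf_{t\to\infty}\|f^{N,1}_t-f_t\|_0\ge c\,\varepsilon_N-C/N.$$

(ii) *Let $f_{\rm in}=\frac12(\delta_e+\delta_{-e})$ with $|e|=1$, and let $t_0=1/64$. For $2\le\ell\le N$,*
$$\|f^{N,\ell}_{t_0}-f_{t_0}^{\otimes\ell}\|_0\ge c\min(1,\ell^2/N).$$

Since $N\varepsilon_N\uparrow\|f_{\rm in}\|_4$, the uniform one-particle error is $O(1/N)$ if and only if the fourth moment is finite. Otherwise it is exactly of order $\varepsilon_N$.

The proof also gives relaxation to equilibrium at a speed independent of $N$, a question raised by Kac. No chaos assumption on the initial law is needed.

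**Corollary 4.3.** *Start the process from any symmetric law on $\{\sum v_i=0,\ \sum|v_i|^2=N\}$. Let $F_t^{N,\ell}$ be its $\ell$-particle marginal, and let $\mathcal M$ be the centred Maxwellian of unit energy. Then*
$$\|F_t^{N,\ell}-\mathcal M^{\otimes\ell}\|_0\le C\big(\ell^2/N+\ell e^{-\lambda t}\big).$$

### 4.3. Estimates on the limiting flow

**Lemma 4.4.** *If $f^n\to f$ weakly and $\|f^n\|_2\to\|f\|_2<\infty$, then $S_tf^n\to S_tf$ weakly for every $t$.*

*Proof.* The curves $S_tf^n$ are tight and uniformly Lipschitz for $\|\cdot\|_0$. Hence every subsequence has a further subsequence converging weakly for all $t$, to some $g_t$. Since $\gamma<2$, we can pass to the limit in the time-integrated equation. By (F2), $g_t$ has the same momentum and energy as $f$.

The curve $g_t$ is Lipschitz for $\|\cdot\|_0$ and has constant energy, so it is continuous for $\|\cdot\|_2$. It is then $C^1$ for $\|\cdot\|_0$, and (F1) gives $g_t=S_tf$. ∎

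For densities with finite entropy, moments of all orders are propagated [El]. By mollification and Lemma 4.4, the same holds for $\mu\in\mathcal P_0$. By interpolation, $t\mapsto S_t\mu$ is then $C^1$ on $[0,\infty)$ for every norm $\|\cdot\|_k$. We call such curves *regular*.

**Moment inequalities.** We recall a Povzner inequality in the form of [BGP]. Put $\mathcal E=\langle v\rangle^2+\langle v_*\rangle^2$. Then $\langle v'\rangle^2=\mathcal E(1+\xi\cdot\sigma)/2$ and $\langle v'_*\rangle^2=\mathcal E(1-\xi\cdot\sigma)/2$, for a vector $\xi=\xi(v,v_*)$ with $|\xi|\le1$. For $k>2$, the function $(\frac{1+x}2)^{k/2}+(\frac{1-x}2)^{k/2}$ increases with $|x|$ and is less than $1$ for $|x|<1$. Since $\inf b>0$,
$$\int b\,(w_k(v')+w_k(v_*'))\,d\sigma\le\theta_k\mathcal E^{k/2},\qquad\theta_k<1.\tag{4.2}$$

Define
$$I_k(v,v_*)=\int B\,\big(w_k(v')+w_k(v'_*)+w_k(v_*)-w_k(v)\big)\,d\sigma.$$
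Then $I_0=2|v-v_*|^\gamma$ and $I_2=2|v-v_*|^\gamma\langle v_*\rangle^2$. For $k>2$, we have $\theta_k\mathcal E^{k/2}\le\theta'w_k(v)+Cw_k(v_*)$ for some $\theta'<1$. Moreover
$$\langle v\rangle^\gamma-\langle v_*\rangle^\gamma\le|v-v_*|^\gamma\le\langle v\rangle^\gamma+\langle v_*\rangle^\gamma.$$
Young's inequality therefore gives
$$I_k\le-c\langle v\rangle^{k+\gamma}+C\langle v_*\rangle^{k+\gamma}\qquad(k>2).\tag{4.3}$$
It also gives, for all $k\ge0$,
$$\|Q(h,g)\|_k\le C\big(\|h\|_{k+\gamma}\|g\|_0+\|h\|_0\|g\|_{k+\gamma}\big).\tag{4.4}$$

For a probability measure $\mu$ with $\|\mu\|_2\le3$, (4.2) with $k=4$ yields
$$\langle Q(\mu,\mu),w_4\rangle\le-c\|\mu\|_{4+\gamma}+C\|\mu\|_4\le-c'\|\mu\|_{4+\gamma}+C'.\tag{4.5}$$
By (4.1), this applies to the particle system as well. So let $\mu_t$ be either $S_t\mu_0$ with $\mu_0\in\mathcal P_0$, or $\mu^N_{\mathcal V_t}$ with a deterministic initial state. If $\|\mu_0\|_2\le3$, then
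$$\sup_{t\ge0}\Big(\mathbb E\|\mu_t\|_4+\int_t^{t+1}\mathbb E\|\mu_s\|_{4+\gamma}\,ds\Big)\le C\|\mu_0\|_4.\tag{4.6}$$

**Lemma 4.5.** *Let $p_t$ be a regular curve of probability measures with $\|p_t\|_2\le3$. A regular solution of*
$$\partial_t\omega=2Q(p_t,\omega)+g_t\tag{4.7}$$
*satisfies, for almost every $t$,*
$$\frac d{dt}\|\omega\|_0\le C\|\omega\|_2+\|g\|_0,\qquad\frac d{dt}\|\omega\|_2\le C\|\omega\|_2+C\|p\|_{2+\gamma}\|\omega\|_0+\|g\|_2,\tag{4.8}$$
$$\frac d{dt}\|\omega\|_k\le-c\|\omega\|_{k+\gamma}+C\|p\|_{k+\gamma}\|\omega\|_0+\|g\|_k\qquad(k>2).\tag{4.9}$$
*If $g=0$ and $\omega_0$ has all moments, there is a unique regular solution. It is given by an integral kernel acting on $\omega_0$.*

*Proof.* Write $2Q(p,\omega)=-\nu\omega+K\omega$, where
$$\nu(v)=\int|v-v_*|^\gamma p(dv_*),\qquad K\omega=\iiint B\,(\delta_{v'}+\delta_{v'_*}-\delta_{v_*})\,\omega(dv)\,p(dv_*)\,d\sigma.$$
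By dominated convergence, the right derivative of $\|\omega\|_k$ is at most
$$-\int\nu w_k\,d|\omega|+\|K\omega\|_k+\|g\|_k\le\iint I_k\,d|\omega|\,dp+\|g\|_k.$$
This proves (4.8) and (4.9), and (4.9) implies uniqueness.

For existence, iterate Duhamel's formula with $-\nu$ as the free part; this is the branching expansion of [No]. Each term is given by a kernel. It is dominated by the corresponding term in which $\omega_0$ is replaced by $|\omega_0|$ and $-\delta_{v_*}$ by $+\delta_{v_*}$. The partial sums $H\ge0$ of the dominating series satisfy
$$\frac d{dt}\|H\|_k\le\iint I_k\,dH\,dp\le C\|p\|_{k+\gamma}\|H\|_k\qquad(k>2).$$
Hence the series converges in every norm, with locally bounded sum. By (4.4), the sum is a regular solution. ∎

For $\mu\in\mathcal P_0$ with $\|\mu\|_2\le3$, let $L_t^\mu$ be the solution operator for $p_t=S_t\mu$ and $g=0$. Differentiating the Boltzmann equation in time and using uniqueness, we get
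$$\partial_tS_t\mu=L_t^\mu\,Q(\mu,\mu).\tag{4.10}$$
Let
$$\mathcal K_s=\{\mu\in\mathcal P_0:\ |\langle\mu,v\rangle|\le s,\ |\langle\mu,|v|^2\rangle-1|\le s\}.$$
On $\mathcal K_{1/2}$ the temperature is bounded below, so (F2)–(F4) hold uniformly.

The next lemma is a version for measures of decay estimates in [Mo, GMM]. We give a direct proof by duality.

**Lemma 4.6.** *Let $\mu\in\mathcal K_{1/2}$, $\mathcal M=\mathcal M_\mu$ and $\mathcal L=2Q(\mathcal M,\cdot)$. If $z$ has all moments and has zero mass, momentum and energy, then $\|e^{t\mathcal L}z\|_3\le Ce^{-\lambda t}\|z\|_3$.*

*Proof.* Write $[\psi]=\sup|\psi|/w_3$, and let $[\psi_0]\le1$. Subtracting from $\psi_0$ its $L^2(\mathcal M)$-projection on $\operatorname{span}(1,v,|v|^2)$ does not change $\langle e^{t\mathcal L}z,\psi_0\rangle$. We may thus assume that this projection is zero and that $[\psi_0]\le C$.

The function $\psi_t(v)=\langle e^{t\mathcal L}\delta_v,\psi_0\rangle$ solves $\partial_t\psi=-\nu\psi+K^*\psi$, and $[\psi_t]\le Ce^{Ct}$. By (F4), $\|\psi_t\|_{L^2(\mathcal M)}\le Ce^{-\lambda t}$. It remains to show that $[\psi_t]$ decays exponentially.

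We have $0<\nu_0\le\nu\le Cw_\gamma$. We claim that for some $\theta<1$,
$$|K^*\psi|\le\nu w_3\big(\theta[\psi]+C\|\psi\|_{L^2(\mathcal M)}\big).\tag{4.11}$$
Indeed $|K^*\psi|\le[\psi]\big(\nu w_3+\int I_3\,\mathcal M(dv_*)\big)$. By (4.3), this gives (4.11) for $|v|\ge R$, with $R$ large.

Now let $|v|\le R$, and put $n=(v_*-v)/|v_*-v|$. In the integral defining $K^*\psi$, the region where $|v_*|>R'$ or $|\sigma\cdot n|>1-\delta$ contributes at most $\frac12\nu_0[\psi]$, provided $R'$ is large and $\delta$ is small.

On the remaining region we use the change of variables of [ADVW]. For fixed $\sigma$, the map $v_*\mapsto v'$ is injective, because $|v_*-v|=|v'-v|^2/((v'-v)\cdot\sigma)$. Its Jacobian is $2^{-d}(1+\sigma\cdot n)\ge2^{-d}\delta$. The same holds for $v_*'$, with $-\sigma$ in place of $\sigma$. This region therefore contributes at most $C\int_{|y|\le R+R'}|\psi(y)|\,dy\le C\|\psi\|_{L^2(\mathcal M)}$, which proves (4.11).

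Choose $0<\kappa<\min(\lambda,\nu_0)$ with $\theta\nu_0/(\nu_0-\kappa)<1$, and let $X(t)=\sup_{s\le t}e^{\kappa s}[\psi_s]$. Duhamel's formula with the factor $e^{-\nu t}$, together with (4.11), gives
$$X(t)\le C+\frac{\nu_0}{\nu_0-\kappa}\big(\theta X(t)+C\big).$$
Hence $X$ is bounded. ∎

**Proposition 4.7 (Differential stability).** *Let $\mu,\tilde\mu\in\mathcal K_{1/2}$, and put*
$$h=\tilde\mu-\mu,\qquad\rho=\|h\|_0\|h\|_4+\|\mu\|_4\|h\|_0^2.$$
*With the notation* (3.1), *for all $t\ge0$,*
$$\|\mathsf d_t\|_0^2+\|r_t\|_0\le C\rho\,e^{-\kappa t}.\tag{4.12}$$
*Here $\kappa=0$ in general, and $\kappa$ is a positive constant if $\mu$ and $\tilde\mu$ have the same momentum and energy. With $\kappa=0$, the estimate also holds for $\mu\in\mathcal K_{1/4}$ and arbitrary $\tilde\mu\in\mathcal P_0$.*

*Proof.* Put $a=\sqrt\rho$ and $A=\|\mu\|_4+\|\tilde\mu\|_4$. Since $\|h\|_2^2\le\|h\|_0\|h\|_4$ and $\|h\|_0\le2$,
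$$\|h\|_2+\sqrt A\,\|h\|_0\le Ca.\tag{4.13}$$
Both $\mathsf d$ and $r$ solve equations of the form (4.7):
$$\partial_t\mathsf d=2Q\big(\tfrac12(S_t\mu+S_t\tilde\mu),\mathsf d\big),\qquad\partial_tr=2Q(S_t\mu,r)+Q(\mathsf d,\mathsf d),\quad r_0=0 .$$
For either choice of $p_t$, we deduce from (F2), (4.6) and $\|p\|_3^2\le\|p\|_2\|p\|_4$ that
$$\|p_t\|_{2+\gamma}\le C\min(\sqrt A,1/t)\quad(t\le1),\qquad\int_0^1\|p_t\|_{4+\gamma}\,dt\le CA.\tag{4.14}$$

*Step 1. A linear estimate for $t\le1$.* Let $\omega$ solve (4.7), with
$$\|\omega_0\|_2+\sqrt A\,\|\omega_0\|_0+\sup_{t\le1}\|g_t\|_0+\int_0^1\|g_t\|_2\,dt\le\alpha .$$
Put $Y(t)=\sup_{s\le t}\|\omega_s\|_2$. The first inequality of (4.8) gives $\|\omega_t\|_0\le\|\omega_0\|_0+Ct(Y(t)+\alpha)$. We multiply the first summand by the bound $\sqrt A$ of (4.14), and the second by the bound $1/t$. This gives
$$\|p_t\|_{2+\gamma}\|\omega_t\|_0\le C(\alpha+Y(t)).$$
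The second inequality of (4.8) and Gronwall's lemma now yield
$$\|\omega_t\|_2\le C\alpha,\qquad\|\omega_t\|_0\le\|\omega_0\|_0+C\alpha t.\tag{4.15}$$

Suppose in addition that $k>2$, $q=(k-2)/\gamma$ and $\|g_t\|_k\le\alpha t^{-q-1}$. By (F2), $t^{q+1}\|p_t\|_{k+\gamma}\le C$. Also $(q+1)t^qw_k-ct^{q+1}w_{k+\gamma}\le Cw_2$, since this is $w_2$ times a function of $t\langle v\rangle^\gamma$ that is bounded above. So (4.9) gives $\frac d{dt}(t^{q+1}\|\omega\|_k)\le C\alpha$, and hence
$$\|\omega_t\|_k\le C\alpha t^{-q}.\tag{4.16}$$

*Step 2. Estimates of $\mathsf d$ and $r$ for $t\le1$.* By (4.13), Step 1 applies to $\mathsf d$ with $\alpha=Ca$, for every $k>2$. In particular $\|\mathsf d_t\|_{2+\gamma}\le Ca/t$. Moreover, (4.9) and (4.14) give $\|\mathsf d_t\|_4\le\|h\|_4+CaA$. Using the latter bound for $t\le1/A$ and the former for $t\ge1/A$,
$$\int_0^1\|\mathsf d_t\|_{2+\gamma}\,dt\le\|h\|_4+Ca(1+\log A).$$
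Since $1+\log A\le2\sqrt A$, we obtain from (4.15) and (4.13) that
$$\int_0^1\|\mathsf d_t\|_{2+\gamma}\|\mathsf d_t\|_0\,dt\le\|h\|_0\big(\|h\|_4+Ca\sqrt A\big)+Ca^2\le C\rho .$$
By (4.4), the source $g=Q(\mathsf d,\mathsf d)$ therefore satisfies
$$\|g_t\|_0\le C\rho,\qquad\int_0^1\|g_t\|_2\,dt\le C\rho,\qquad\|g_t\|_4\le C\rho\,t^{-2/\gamma-1}.$$
So Step 1 applies to $r$, with $\alpha=C\rho$ and $k=4$. This proves (4.12) for $t\le1$, together with
$$\|\mathsf d_1\|_5\le Ca,\qquad\|r_1\|_4\le C\rho.$$

*Step 3. A linear estimate for $t\ge1$.* On this range, all moments of $p_t$ are bounded by (F2). Let $k\in\{4,5\}$, and let $\kappa\ge0$ be small compared with $\lambda$ and with the constant $c$ in (4.9). Let $\omega$ solve (4.7), with $\|\omega_1\|_k\le\alpha$ and $\|g_t\|_k\le\alpha e^{-\kappa t}$. Suppose that $\omega=\omega_\infty+z$, where:

- $\omega_\infty$ is constant in time, $\|\omega_\infty\|_3\le\alpha$, and $\omega_\infty=0$ if $\kappa>0$;
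- $z$ has zero mass, momentum and energy;
- $\partial_tz=\mathcal Lz+G$, with $\|G_t\|_3\le Ce^{-\lambda t}\|\omega_t\|_4+\alpha e^{-\kappa t}$.

We claim that
$$\|\omega_t\|_k\le C\alpha e^{-\kappa t}.\tag{4.17}$$
Let $X(t)=\sup_{1\le s\le t}e^{\kappa s}\|\omega_s\|_0$. By (4.9), $e^{\kappa t}\|\omega_t\|_k\le C(\alpha+X(t))$. The source $G$ has zero mass, momentum and energy, so Duhamel's formula and Lemma 4.6 give
$$X(t)\le C\alpha+C\int_1^te^{-\lambda s}X(s)\,ds .$$
Since $e^{-\lambda s}$ is integrable, Gronwall's lemma gives $X\le C\alpha$. This proves (4.17).

*Step 4. Estimates of $\mathsf d$ and $r$ for $t\ge1$.* Put $u=S_t\mu-\mathcal M_\mu$ and $\tilde u=S_t\tilde\mu-\mathcal M_{\tilde\mu}$. By (F2), (F3) and $\|u\|_4^2\le\|u\|_2\|u\|_6$, we have $\|u\|_4+\|\tilde u\|_4\le Ce^{-\lambda t}$.

Let $D=\mathcal M_{\tilde\mu}-\mathcal M_\mu$. A Maxwellian depends smoothly on its momentum and energy, so $\|D\|_4\le C\|h\|_2\le Ca$. When these invariants agree, $D=0$.

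We have $\mathsf d=D+z$ with $z=\tilde u-u$. Since $Q(\mathcal M_\mu+\mathcal M_{\tilde\mu},D)=0$,
$$\partial_tz=\mathcal Lz+Q(u+\tilde u,\mathsf d)+Q(D,\tilde u-u).$$
By (4.4), Step 3 applies with $k=5$ and $\alpha=Ca$, taking $\kappa>0$ if $D=0$ and $\kappa=0$ otherwise. Thus $\|\mathsf d_t\|_5\le Cae^{-\kappa t}$.

Next, $r$ has zero mass, momentum and energy, and
$$\partial_tr=\mathcal Lr+2Q(u,r)+Q(\mathsf d,\mathsf d),\qquad\|Q(\mathsf d,\mathsf d)\|_4\le C\rho e^{-2\kappa t}.$$
Step 3 with $k=4$, $\omega_\infty=0$ and $\alpha=C\rho$ completes the proof of (4.12).

*Step 5. Large perturbations.* Let $\mu\in\mathcal K_{1/4}$ and $\tilde\mu\notin\mathcal K_{1/2}$. Then $\rho\ge\|h\|_2^2\ge1/16$. For small $s>0$, the measure $\mu+sh$ lies in $\mathcal K_{1/2}$, and the corresponding value of $\rho$ is $s^2\rho$. Hence $s\|L_t^\mu h\|_0\le C(s\sqrt\rho+s^2\rho)$, and letting $s\to0$ gives $\|L_t^\mu h\|_0\le C\sqrt\rho$. Since $\|\mathsf d_t\|_0\le2$ and $\rho\ge1/16$, (4.12) follows with $\kappa=0$. ∎

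### 4.4. Proof of Theorem 4.1

We first apply Theorem 2.1 to an initial law $\bar f$ satisfying
$$\|\bar f\|_4<\infty,\qquad|\langle\bar f,v\rangle|\le1/8,\qquad|\langle\bar f,|v|^2\rangle-1|\le1/8.$$
We take $T=\infty$, the total variation norm, and
$$\chi=8(v,|v|^2),\qquad m=64w_4.$$
Then $\mathcal K\subset\mathcal K_{1/4}$. It is enough to consider continuous $\varphi$ with $|\varphi|\le1$.

**Proof of (H1) and (H4).** The generator is symmetric. Lemma 4.4 shows that $V\mapsto\Phi_t(\mu_V^n)$ is continuous. Together with the law of large numbers, it gives (H4).

**Proof of (H3).** If $h=(\delta_z-g)/N$, then $\rho\le4N^{-2}\langle\mu+g+\delta_z,w_4\rangle$. The last assertion of Proposition 4.7 gives (H3) with $\Lambda=C$.

**Proof of (H2).** Let $\mu=\mu^N_V\in\mathcal K_{1/4}$. For $\tilde\mu=\mu^N_{V^{ij}}$, momentum and energy are unchanged, and
$$\rho\le CN^{-2}\big(\langle v_i\rangle^4+\langle v_j\rangle^4+\|\mu\|_4\big).$$
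By (4.10), (4.1) and the kernel representation of $L_s^\mu$,
$$\partial_s\Phi_s(\mu)=D\Phi_s(\mu)Q(\mu,\mu)=\frac1N\sum_{i<j}\int B\;D\Phi_s(\mu)(\mu^N_{V^{ij}}-\mu)\,d\sigma .$$
So (3.2) and Proposition 4.7 give, with $\kappa>0$,
$$\big|(G^N-\partial_s)\Phi_s(\mu^N_V)\big|\le\frac{C\ell^2}Ne^{-\kappa s}\big(\|\mu\|_{4+\gamma}+\|\mu\|_4\|\mu\|_\gamma\big)\le\frac{C\ell^2}Ne^{-\kappa s}\|\mu\|_{4+\gamma}.$$
The process stays on a compact sphere, on which the jump rates are bounded, and its empirical measure stays in $\mathcal K_{1/4}$. Dynkin's formula for $\Phi_{t-s}(\mu^N_{\mathcal V_s})$ and (4.6) therefore give
$$\begin{aligned}|\mathbb E_V\Phi_0(\mu^N_{\mathcal V_t})-\Phi_t(\mu^N_V)|&\le\frac{C\ell^2}N\int_0^te^{-\kappa(t-s)}\,\mathbb E_V\|\mu^N_{\mathcal V_s}\|_{4+\gamma}\,ds\\&\le\frac{C\ell^2}N\|\mu^N_V\|_4.\end{aligned}\tag{4.18}$$
This is (H2) with $\eta=C\ell^2/N$. Theorem 2.1 now yields
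$$\sup_{t\ge0}\|\bar f^{N,\ell}_t-(S_t\bar f)^{\otimes\ell}\|_0\le C\ell^2\|\bar f\|_4/N.\tag{4.19}$$

**Data of finite energy.** We may assume $\varepsilon_N\le1/8$, since otherwise the theorem is trivial. Let $\bar f$ be the image of $f_{\rm in}$ under $v\mapsto v\mathbf 1_{|v|^2\le N}$. Then
$$\int_{|v|^2>N}w_2\,df_{\rm in}\le\varepsilon_N,\qquad\|\bar f\|_4\le3N\varepsilon_N .$$
So (4.19) applies, and its right side is at most $C\ell^2\varepsilon_N$. Also $\|f_{\rm in}^{\otimes N}-\bar f^{\otimes N}\|_0\le2Nf_{\rm in}(|v|^2>N)\le2\varepsilon_N$, and the particle dynamics does not increase total variation. It remains to prove that
$$\|S_tf_{\rm in}-S_t\bar f\|_0\le C\varepsilon_N.\tag{4.20}$$

Let $f^n$ be the empirical measure of $n$ independent samples from $f_{\rm in}$, and let $\bar f^n$ be its truncation. Pass from $\bar f^n$ to $f^n$ by restoring the truncated points one at a time, in order of increasing modulus. Almost surely, for large $n$, all intermediate measures lie in $\mathcal K_{1/2}$.

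When the point $v$ is restored, $h=(\delta_v-\delta_0)/n$. The current measure $\mu$ is supported in the ball of radius $|v|$, so $\|\mu\|_4\le3\langle v\rangle^2$ and $\sqrt\rho\le C\langle v\rangle^2/n$. Summing the bounds of Proposition 4.7,
$$\|S_tf^n-S_t\bar f^n\|_0\le C\int_{|v|^2>N}w_2\,df^n.$$
Lemma 4.4 and the weak lower semicontinuity of total variation give (4.20). ∎

### 4.5. Proofs of Corollary 4.3 and Theorem 4.2

*Proof of Corollary 4.3.* On the sphere, Hölder's inequality gives $\|\mu\|_{4+\gamma}\ge c\|\mu\|_4^{1+\gamma/2}$. By (4.5) and Jensen's inequality, $y(t)=\mathbb E\|\mu^N_{\mathcal V_t}\|_4$ satisfies $y'\le-cy^{1+\gamma/2}+C$. Hence $y(1)\le C$, whatever the initial law.

For $t\ge1$, apply Lemma 3.1 at time $t$, then (4.18) between times $1$ and $t$, and then (F3) to $S_{t-1}\mu^N_{\mathcal V_1}$. For $t\le1$ the bound is trivial. ∎

*Proof of Theorem 4.2* (i). Let $U$ be the mean of $\mu_0=\mu^N_{\mathcal V_0}$ and let $1+S$ be its energy. Thus $S=N^{-1}\sum_i\xi_i$, where the $\xi_i=|v_i|^2-1$ are independent and centred.

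Condition on $\mu_0$ and normalize the velocities. By Corollary 4.3, as $t\to\infty$ the conditional law of one particle is asymptotically within $C/N$ of $\mathcal M_{\mu_0}$. This is trivially true if $\mu_0$ is a Dirac mass.

Let $\psi(v)=e^{-|v|^2/2}$ and $J(x)=(1+x/d)^{-d/2}$. A Gaussian integral gives $\langle\mathcal M_{\mu_0},\psi\rangle\ge J(1+S)-|U|^2/2$, and (F3) gives $\langle f_t,\psi\rangle\to J(1)$. Since $\mathbb E|U|^2=1/N$,
$$\liminf_{t\to\infty}\|f_t^{N,1}-f_t\|_0\ge\mathbb EJ(1+S)-J(1)-C/N .$$

Let $H(x)=\max(-5,\min(x,5))$. Since $J''>0$ on $[0,\infty)$, we have $J(1+x)-J(1)-J'(1)x\ge c\,xH(x)$ for $x\ge-1$. As $\mathbb ES=0$, it is enough to bound $\mathbb E[SH(S)]$ from below.

The variable $S'=S-\xi_1/N$ is independent of $\xi_1$. Since $\mathbb E|S'|\le2$, we have $\mathbb P(|S'|\le4)\ge1/2$. Therefore
$$\mathbb E[SH(S)]=\mathbb E\big[\xi_1\big(H(S'+\xi_1/N)-H(S')\big)\big]\ge\tfrac12\,\mathbb E\min(\xi_1^2/N,|\xi_1|).$$
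The right side is at least $c\varepsilon_N-C/N$, because $\xi_1\ge\langle v_1\rangle^2/2$ when $|v_1|^2\ge3$. ∎

*Proof of Theorem 4.2* (ii). The gain part of $Q(f,f)$ has no atoms, so the only possible atoms of $f_t$ are $\pm e$. Hence $\mathcal A=\{(v,-v):v\ne\pm e\}$ is null for $f_t^{\otimes2}$. We show that, with probability at least $c\min(1,\ell^2/N)$, some pair among the first $\ell$ particles lies in $\mathcal A$ at time $t_0$.

The energy per particle is $1$, so a particle of unit speed collides at rate at most $2$. Let $n_\pm(s)$ count the particles among the first $\ell$ that started at $\pm e$ and have not collided by time $s$.

With probability at least $1/2$, both $n_\pm(0)\ge\ell/4$. This follows from Chebyshev's inequality for $\ell\ge8$, and by inspection for $2\le\ell\le7$. On average, at most $\ell/32$ of the first $\ell$ particles collide before $t_0$. By Markov's inequality, both $n_\pm(t_0)\ge\ell/8$ with probability at least $1/4$.

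Let $\tau$ be the first time that a particle counted by $n_+$ collides with one counted by $n_-$. Its intensity is $2^\gamma n_+n_-/N$, and the $n_\pm$ are nonincreasing. So
$$\mathbb P(\tau\le t_0)\ge\frac{t_0\ell^2}{64N}\Big(\frac14-\mathbb P(\tau\le t_0)\Big),$$
which gives $\mathbb P(\tau\le t_0)\ge c\min(1,\ell^2/N)$. At time $\tau$ the pair takes the velocities $(\sigma,-\sigma)$, which lie in $\mathcal A$ almost surely. With conditional probability at least $e^{-4t_0}$, neither particle collides again before $t_0$. ∎

## 5. Maxwell molecules and inelastic collisions with a thermal bath

### 5.1. The model

Let $E=\mathbb R^d$. Between collisions, the particles move independently with generator $A=\beta\Delta$, where $\beta\ge0$. Each pair collides at rate $1/N$, according to a Markov kernel $\Gamma$ on $E^2$ that commutes with the exchange of the two particles.

We let $A$ and $\Gamma$ act on measures as well, and write $\operatorname{Tr}$ for integration of the last variable. The limit equation is
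$$\partial_tf=Af+q,\qquad q=\operatorname{Tr}(\Gamma-1)(f\otimes f).$$
Up to the normalization of the collision rate, this includes the models of [MMW, Sections 5 and 7].

### 5.2. Statement of the result

**Theorem 5.1.** *For $T<\infty$ there is $C_T$, depending only on $T$, with the following property. For every probability measure $f_{\rm in}$, every $1\le\ell\le N$ and all Borel $\varphi_j:E\to\mathbb C$ with $|\varphi_j|\le1$,*
$$\sup_{t\le T}|\langle f_t^{N,\ell}-f_t^{\otimes\ell},\varphi_1\otimes\dots\otimes\varphi_\ell\rangle|\le C_T\frac\ell N .$$
*This is optimal. For Maxwell molecules with cut-off and $f_{\rm in}=\frac12(\delta_e+\delta_{-e})$, there are $t,c>0$ such that, for every large $\ell$, some $\varphi$ with $|\varphi|\le1$ satisfies*
$$\lim_{N\to\infty}N|\langle f_t^{N,\ell}-f_t^{\otimes\ell},\varphi^{\otimes\ell}\rangle|\ge c\ell.$$

In particular, the characteristic functions of $f^{N,\ell}_t$ and $f_t^{\otimes\ell}$ are uniformly close whenever $\ell=o(N)$. A similar gain from $\ell^2$ to $\ell$ was found by Bobkov [Bo] in the finite de Finetti theorem.

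### 5.3. Proof of Theorem 5.1

We first reduce the problem to two particles. For a probability measure $f$, put $\varphi^\circ=\varphi-\langle f,\varphi\rangle$ and $\operatorname{Var}_f\varphi=\langle f,|\varphi^\circ|^2\rangle$.

**Lemma 5.2.** *Let $X_1,\dots,X_N$ be exchangeable. Assume that $\|\operatorname{Law}(X_1)-f\|_0\le C_0/N$ and that, whenever $|\varphi|\le1$,*
$$\mathbb E\big[\varphi^\circ(X_1)\overline{\varphi^\circ(X_2)}\big]\le C_0\big(N^{-1}\operatorname{Var}_f\varphi+N^{-2}\big).\tag{5.1}$$
*Then, for $\ell\le N$,*
$$\mathsf e(\ell):=\sup_{|\varphi_j|\le1}\Big|\mathbb E\prod_{j\le\ell}\varphi_j(X_j)-\prod_{j\le\ell}\langle f,\varphi_j\rangle\Big|\le C(C_0)\frac\ell N.$$

*Proof.* The function $\mathsf e$ is nondecreasing and at most $2$. Let $\ell\le N/8$, and put $m_j=\langle f,\varphi_j\rangle$ and $\sigma_j^2=1-|m_j|^2\ge\operatorname{Var}_f\varphi_j$. The difference to be estimated equals
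$$\sum_{j\le\ell}\mathbb E\Big[\varphi_j^\circ(X_j)\prod_{i<j}\varphi_i(X_i)\Big]\prod_{k>j}m_k .$$

Fix $j$. Choose $\lfloor N/(2\ell)\rfloor$ disjoint blocks of $\ell$ indices. Let $U$ be the average over these blocks of the corresponding copies of $\prod_{i<j}\varphi_i(X_i)$. Let $W$ be the average of $\varphi_j^\circ(X_i)$ over the remaining indices, of which there are at least $N/2$. By exchangeability, the $j$-th expectation equals $\mathbb E[UW]$.

Put $\pi=\prod_{i<j}m_i$. Expanding the squares, we find
$$\mathbb E|U-\pi|^2\le\frac{16\ell}N+3\mathsf e(2\ell),\qquad\mathbb E|W|^2\le C\Big(\frac{\sigma_j^2}N+\frac1{N^2}\Big),\qquad|\mathbb EW|\le\frac{C_0}N .$$
Moreover $\sum_j\sigma_j^2\prod_{k>j}|m_k|^2$ telescopes and is at most $1$. Hence $\sum_j\sigma_j\prod_{k>j}|m_k|\le\sqrt\ell$.

Writing $\mathbb E[UW]=\mathbb E[(U-\pi)W]+\pi\mathbb EW$ and using the Cauchy–Schwarz inequality, we get
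$$\mathsf e(\ell)\le C\frac\ell N+C\sqrt{\frac\ell N}\,\sqrt{\frac\ell N+\mathsf e(2\ell)} .$$
So $x=\max_{\ell\le N}N\mathsf e(\ell)/\ell$ satisfies $x\le\max(16,\,C+C\sqrt{1+2x})$, and is therefore bounded. ∎

We now check the assumptions of the lemma for $X=\mathcal Z_t$ and $f=f_t$. We may replace $A$ by the bounded Markov generator $\epsilon^{-1}(e^{\epsilon\beta\Delta}-1)$, provided the constants do not depend on $\epsilon$. Indeed, its transition kernels converge in total variation to the heat kernels as $\epsilon\to0$. The particle laws then converge by conditioning on the collision times, and $f_t$ converges by Duhamel's formula and Gronwall's lemma.

*Step 1. The first correction.* This expansion is classical; see [PP]. Let
$$\mathcal L_th=Ah+\operatorname{Tr}(\Gamma-1)(h\otimes f_t+f_t\otimes h),\qquad\Sigma_t=(\Gamma-1)(f_t\otimes f_t)-q_t\otimes f_t-f_t\otimes q_t.$$
With zero initial data, solve
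$$\partial_tg_2=(\mathcal L_t\otimes1+1\otimes\mathcal L_t)g_2+\Sigma_t,\qquad\partial_tg_1=\mathcal L_tg_1+\operatorname{Tr}(\Gamma-1)g_2-q_t .$$
Then $\|g_1\|_0+\|g_2\|_0\le C_T$. The measure $g_1$ has zero mass, and $\Sigma$ and $g_2$ have zero marginals.

On $E^n$, put $H_n=\sum_ig_1^{(i)}+\sum_{i<j}g_2^{(i,j)}$. Superscripts indicate the variables occupied, and all other variables carry $f_t$. We claim that
$$\|f_t^{N,n}-f_t^{\otimes n}-N^{-1}H_n\|_0\le C_Tn^4/N^2\qquad(1\le n\le N).\tag{5.2}$$

Let $A_n=\sum_{i\le n}A_i$, $T_n=\sum_{i<j\le n}(\Gamma_{ij}-1)$ and $C_n=\sum_{k\le n}\operatorname{Tr}(\Gamma_{k,n+1}-1)$. The marginals solve the hierarchy
$$\partial_tf^{N,n}=(A_n+N^{-1}T_n)f^{N,n}+(1-n/N)\,C_nf^{N,n+1}.$$
We also have
$$\partial_tf^{\otimes n}=A_nf^{\otimes n}+C_nf^{\otimes(n+1)},\qquad T_nf^{\otimes n}-nC_nf^{\otimes(n+1)}=\sum_{i<j}\Sigma^{(i,j)}-\sum_iq^{(i)}.$$
Sorting the terms of $C_nH_{n+1}$ according to the variables occupied by $g_1$ and $g_2$, we obtain
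$$\partial_tH_n=A_nH_n+C_nH_{n+1}+T_nf^{\otimes n}-nC_nf^{\otimes(n+1)}.$$
So $f^{\otimes n}+N^{-1}H_n$ solves the hierarchy up to the residual $N^{-2}(T_nH_n-nC_nH_{n+1})$, whose norm is at most $C_Tn^4/N^2$.

Let $D_n$ be the measure on the left of (5.2). Then $\operatorname{Tr}D_{n+1}=D_n$, and $A_n+N^{-1}T_n$ generates a contraction semigroup. Hence
$$\frac d{dt}\|D_n\|_0\le n\Big(1-\frac nN\Big)\big(\|D_{n+1}\|_0-\|D_n\|_0\big)+C_T\frac{n^4}{N^2},$$
where the first term is absent for $n=N$. This is a finite cooperative system. Since $n((n+1)^4-n^4)\le15n^4$, the family $C_Te^{16t}n^4/N^2$ is a supersolution. This proves (5.2).

*Step 2. A variance estimate.* By (5.2), the first assumption of Lemma 5.2 holds, and (5.1) will follow from
$$\langle g_2(t),\varphi\otimes\bar\varphi\rangle\le C_T\operatorname{Var}_{f_t}\varphi.\tag{5.3}$$
Solve $-\partial_s\psi_s=\mathcal L_s^*\psi_s$ with $\psi_t=\varphi$, and then subtract from $\psi_s$ its $f_s$-mean. Let $\mathbf E_s$ be the expectation when $(v,v_*)$ has law $f_s^{\otimes2}$ and $(v',v_*')$ is drawn from $\Gamma(v,v_*;\cdot)$. Since $\Sigma_s$ has zero marginals and $\psi_s$ is centred,
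$$\langle g_2(t),\varphi\otimes\bar\varphi\rangle=\int_0^t\langle\Sigma_s,\psi_s\otimes\bar\psi_s\rangle\,ds=\int_0^t\mathbf E_s[\psi'\,\overline{\psi_*'}]\,ds\le\int_0^t\mathbf E_s|\psi'|^2\,ds .$$

Put $V(s)=\langle f_s,|\psi_s|^2\rangle$ and $a=\psi+\psi_*$, so that $\mathbf E_s|a|^2=2V$. Using $A|\psi|^2\ge2\operatorname{Re}(\bar\psi A\psi)$ and the symmetry of $\Gamma$,
$$V'\ge\mathbf E_s|\psi'|^2-V-\operatorname{Re}\mathbf E_s[\bar a(\psi'+\psi'_*-a)]=\mathbf E_s|\psi'-a|^2-V .$$
Therefore $V(s)\le e^tV(t)$ and $\int_0^t\mathbf E_s|\psi'-a|^2\,ds\le e^tV(t)$. Since $\mathbf E_s|\psi'|^2\le2\mathbf E_s|\psi'-a|^2+4V$, we obtain (5.3). Lemma 5.2 now gives the upper bound.

*Step 3. Optimality.* In the stated example $\beta=0$, so $g_2(t)=t\Sigma_0+o(t)$. The measure $\Sigma_0$ charges the set $\{(v,-v):v\ne\pm e\}$. Hence $g_2(t)\ne0$ for some small $t$. By polarization, there is a bounded real $\zeta$ with $\langle g_2,\zeta\otimes\zeta\rangle\ne0$, and we may assume $\langle f_t,\zeta\rangle=0$.

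Take $\varphi=\exp(i\zeta/\sqrt\ell)$ and put $m_0=\langle f_t,\varphi\rangle=1+O(1/\ell)$. By (5.2),
$$\lim_{N\to\infty}N\langle f_t^{N,\ell}-f_t^{\otimes\ell},\varphi^{\otimes\ell}\rangle=\ell m_0^{\ell-1}\langle g_1,\varphi\rangle+\binom\ell2m_0^{\ell-2}\langle g_2,\varphi\otimes\varphi\rangle .$$
Here $|m_0|^\ell$ is bounded below for large $\ell$. Since $g_1$ has zero mass and $g_2$ has zero marginals,
$$\langle g_1,\varphi\rangle=O(\ell^{-1/2}),\qquad\langle g_2,\varphi\otimes\varphi\rangle=-\ell^{-1}\langle g_2,\zeta\otimes\zeta\rangle+O(\ell^{-3/2}).$$
The limit therefore has modulus at least $c\ell$ for large $\ell$. ∎
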